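# Magnetic billiards that are integrable near the boundary are circular

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth planar billiard in a nonzero constant magnetic field, weak or strong. We prove that if a neighbourhood of the boundary of the phase annulus is filled by invariant graphs, then the table is a disc. This proves the magnetic Birkhoff conjecture of Bialy and Mironov in that form, and answers Bialy's question on total integrability in a strong field. The two boundary circles of the phase annulus carry different Lazutkin coordinates. Integrability forces these coordinates to be proportional, and this happens only for a circle.

## 1. Introduction

Let $\gamma$ be a $C^\infty$ simple closed plane curve, parametrized counterclockwise by arclength $s$. Write $\theta$ for its tangent angle, $\kappa$ for its curvature and $n=J\gamma'$ for its inner normal. Here $R_\varepsilon$ is rotation by $\varepsilon$ and $J=R_{\pi/2}$.

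In a magnetic field of strength $\beta>0$, a particle moves inside $\gamma$ along counterclockwise Larmor circles of radius $r=1/\beta$, and reflects elastically [RB]. The billiard map acts on the annulus $\mathcal A=\gamma\times[0,\pi]$. The state $(s,\varepsilon)$ has outgoing velocity $R_\varepsilon\gamma'(s)$.

Call the field **admissible** if $\kappa\neq\pm\beta$ everywhere and each circle of radius $r$ tangent to $\gamma$ meets $\gamma$ only at the point of tangency. This includes both standard regimes:

- *Weak field:* $\beta<\min\kappa$.
- *Strong field:* $r$ is less than the radius of a tubular neighbourhood of $\gamma$. Convexity is not required.

The disc is integrable. Bialy and Mironov [BM] conjectured that it is the only integrable magnetic billiard, both for polynomial integrals and for broader notions of integrability.

### Previous results

- Bialy [B] proved that in a **weak** field the table is a disc if **all** of $\mathcal A$ is filled by invariant essential circles. The strong-field case was left open in [BMS]. It is Bialy's Question 1 in the 2026 problem list [A+].
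- Bialy and Mironov [BM] (weak fields) and Bialy, Mironov and Shalom [BMS] (strong fields) excluded integrals **polynomial in the velocity** on a noncircular table, for all but finitely many $\beta$. Bhandari [Bh] removed the exceptional values for strong fields.
- For **zero** field, the recent preprints [O] prove that integrability near the boundary forces an ellipse.

### New results

**Theorem 1.** *Let the field be admissible. If every point in some neighbourhood of $\partial\mathcal A$ lies on an invariant graph over $\gamma$, then $\gamma$ is a circle.*

The neighbourhood may be arbitrarily thin. No symmetry, analyticity or closeness to a disc is assumed. We use only the following consequence of the hypothesis.

> **(P)** Every finite orbit segment that stays sufficiently close to $\partial\mathcal A$, and starts and ends at the same point of $\gamma$, ends in its initial state.

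**Corollary 2.** *In an admissible field, each of the following forces $\gamma$ to be a circle.*

*(a) The billiard is totally integrable, that is, $\mathcal A$ is foliated by invariant graphs.*

*(b) There is a first integral in $C^\infty(\mathcal A)$ that is not constant to infinite order along either boundary circle.*

Part (a) answers Bialy's question. Part (b) covers every nonconstant smooth integral on $\mathcal A$ that is polynomial, or merely analytic, in the velocity. It therefore contains [Bh], and it removes the exceptional weak fields of [BM] for smooth tables.

Our proof needs both components of $\partial\mathcal A$. In zero field they are equivalent by time reversal. We make no claim about integrability near only one component, or about fields that are not admissible.

### Method and credit

The starting point is Gasiorek's study of inverse magnetic billiards [G], which builds on Berglund and Kunz [BK]. There the inner and outer arcs of a Larmor circle are treated as dual trajectories, and the dynamics is generated by length plus flux. The two grazing ends have *different* normal forms, governed by $1-r\kappa$ and $1+r\kappa$. In [G] these normal forms produce invariant curves. Here we play them against each other to obtain rigidity.

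Sections 3–6 follow the outline of the first two parts of [O]:

1. Periodic invariant curves give analyticity. The Fourier test used for this goes back to [ADK].
2. A chain of reflections is algebraically determined by the jets of its ends, and this prevents partial analytic continuation.

The results of [O] concern zero field and are not used, so we prove what we need. The third part of [O], a long growth analysis, is replaced by the comparison of the two ends in Section 7.

From now on we assume (P).

## 2. The grazing map

Until Section 7, we allow $r=1/\beta$ to have either sign. Let $\Omega$ be the area form of the plane. If $P=Q+rJv$ with $|v|=1$, then
$$P^*\Omega=Q^*\Omega-r\,d(v\cdot dQ).\tag{1}$$

The Larmor centre of the state $(s,\varepsilon)$ is
$$P(s,\varepsilon)=\gamma(s)+rR_\varepsilon n(s).$$
We use this formula for small $\varepsilon$ of both signs. By (1), $P^*\Omega=r\sin\varepsilon\,d\varepsilon\wedge ds$. At $\varepsilon=0$ we have $\partial_sP=(1-r\kappa)\gamma'\ne0$. So $P$ has a fold along $\varepsilon=0$, with critical values $C=\gamma+rn$. The signed distance from $C$ to $P$, in the direction $n$, is
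$$-\frac{r\varepsilon^2}{2(1-r\kappa)}+O(\varepsilon^3).\tag{2}$$

Let $\iota$ be the involution of the fold, so that $P\circ\iota=P$. It exchanges the two intersections of a Larmor circle with $\gamma$. Put $\sigma(s,\varepsilon)=(s,-\varepsilon)$ and $T=\sigma\iota$. Then $T$ fixes $\varepsilon=0$ pointwise, preserves $P^*\Omega$, and satisfies
$$\sigma T\sigma=T^{-1},\qquad s\circ T=s+\frac{2\varepsilon}{\kappa-\beta}+O(\varepsilon^2).$$

By admissibility, the billiard map near $\varepsilon=0$ is $T$ with $r>0$. Near $\varepsilon=\pi$, in the coordinate $\varepsilon-\pi$, it is $T$ with $r<0$. So $T$ satisfies (P) for both signs of $r$. By the symmetry $\sigma$, it does so on both sides of $\varepsilon=0$.

### The generating function

For nearby $s_0<s_1$, let $\ell$ be the chord length and $A$ the signed area between the chord and $\gamma$. Put
$$G(s_0,s_1)=s_1-s_0-\int_0^\ell\sqrt{1-\beta^2v^2/4}\,dv-\beta A.$$
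This is a normalization of the length-plus-flux function of [BK, G].

If $\alpha$ is the angle from the chord to $\gamma'(s_1)$, then $\partial_{s_1}\ell=\cos\alpha$ and $\partial_{s_1}A=\frac12\ell\sin\alpha$. The Larmor arc makes an angle $\chi$ with the chord, where $\sin\chi=\beta\ell/2$. Hence
$$\partial_{s_1}G=1-\cos(\chi-\alpha)=1-\cos\varepsilon_1,$$
and likewise $\partial_{s_0}G=-(1-\cos\varepsilon_0)$. So orbits of $T$ are critical configurations of $\sum G$.

Write $\kappa-\beta=\pm e^{3u}$, and define the **Lazutkin coordinate** $\xi$ by
$$d\xi=|\kappa-\beta|^{2/3}ds=e^{2u}ds.$$
After a homothety, $\xi$ has period $2\pi$. We regard $u$ as a function of $\xi$.

On the arc $[\xi,\xi+\tau]$ put $U(v)=u(\xi+\tau v)=u(\xi)+f(v)$, for $0\le v\le1$. Then
$$ds=\tau e^{-2U}dv,\qquad d\theta=\tau(\beta e^{-2U}\pm e^{U})\,dv,$$
$$\ell^2=\iint\cos(\theta-\theta')\,ds\,ds',\qquad A=\tfrac12\iint_{v'<v}\sin(\theta-\theta')\,ds\,ds'.$$
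Thus $G$ is a holomorphic function of small $(\tau,f)\in\mathbb C\times C[0,1]$, and it is odd in $\tau$. Its leading term is $\frac12\int(\phi-\bar\phi)^2ds$, where $\phi=\theta-\beta s$ and $\bar\phi$ is the mean of $\phi$. This term equals
$$\frac{\tau^3}{2}\min_c\int_0^1\Big(\int_0^ve^f-c\Big)^2e^{-2f(v)}dv$$
for real $f$. Linearizing in $f$ gives
$$G=\frac{\tau^3}{24}\big(1+E(\xi,\tau)\big),\qquad E=\int_0^1k_0f\,dv+O(|\tau|^2+\|f\|^2),\tag{3}$$
where $k_0(v)=3-36(v-\frac12)^2$. This kernel satisfies
$$\int_0^1k_0\,dv=\int_0^1vk_0\,dv=0,\qquad\int_0^1k_0e^{2\pi iv}dv=-\frac{18}{\pi^2}.\tag{4}$$

These formulas define $E$ for any periodic $u$, whether or not $u$ comes from a closed curve. They also make sense when $u$ and $f(v)$ lie in a commutative Banach algebra of functions of $\xi$. By Cauchy's estimates, (3) then holds in the algebra norm. Its constants depend only on $\beta$, the norm of $u$ and the multiplication constant of the algebra.

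For our smooth $u$, (3) and (4) show that $E/\tau^2$ is smooth. In the coordinates $\xi$ and $\tau=\xi\circ T-\xi$ we therefore have
$$T(\xi,\tau)=(\xi+\tau,\ \tau+O(\tau^3)),\qquad P^*\Omega=\tfrac r4\tau(1+O(\tau^2))\,d\tau\wedge d\xi.\tag{5}$$

*Reduction of Corollary 2 to (P).* The formulas above do not use (P). Part (a) is immediate. For (b), let $\sum a_j(\xi)\tau^j$ be the Taylor series of the integral at one end. By (5), invariance makes $a_0$ constant. It also makes the first nonzero $a_j$ with $j\ge1$ constant. So the integral is strictly monotone in $\tau$ near that end, and (P) follows.

## 3. The table is analytic

**Proposition 3.** *The curve $\gamma$ is real analytic.*

*Proof.* It suffices to show that the Fourier coefficients $u_k$ decay exponentially.

**Step 1: periodic orbits.** Let $q$ be large and put $t=2\pi/q$. Set
$$D^\pm g(x)=\pm\frac{g(x\pm t)-g(x)}{t}.$$
Let $\Pi$ subtract the mean over $x+t\mathbb Z$, so that it deletes the Fourier modes divisible by $q$. On the range of $\Pi$, the inverses of $D^\pm$ are bounded uniformly in $q$, both in the sup norm and as Fourier multipliers.

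Write a periodic configuration as $\xi_j=x+jt+w(x+jt)$ with $\Pi w=w$, and put $p=D^+w$. Define
$$V=(1+p)^3E_\xi,\qquad Y=3p^2+3(1+p)^2E+(1+p)^3tE_\tau,$$
where $E$ and its derivatives are evaluated at $(x+w,t(1+p))$. The configuration is critical exactly when $D^-(6p+Y)=V$. This is equivalent to
$$p=\tfrac16\big((D^-)^{-1}\Pi V-\Pi Y\big)\tag{6}$$
together with the vanishing of $\Lambda=(1-\Pi)V$.

Since $E/\tau^2$ is smooth, (6) is a uniform contraction on the real ball $|p|\le1/10$, separately on each orbit $x+t\mathbb Z$. The resulting $w$ has Lipschitz constant $O(t^2)$. So $x\mapsto x+w(x)$ is a bijection.

By (5) and the intermediate value theorem, every $\xi_0$ starts an orbit with steps $t+O(t^2)$ that advances by $2\pi$ in $q$ steps. By (P) this orbit is periodic, so it is given by the solution of (6). Hence $\Lambda\equiv0$.

Let $\tilde u$ be the truncation of $u$ to the modes $|k|\le q^{5/4}$, and let $\tilde E$ be the corresponding function. The functions $E$ and $\tilde E$, and their first derivatives, differ by $O(\|u-\tilde u\|_{C^1})$. By the contraction property, any real solution of (6) for $\tilde E$ in the same ball satisfies
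$$\sup|\tilde\Lambda|\le C\|u-\tilde u\|_{C^1}.\tag{7}$$

**Step 2: weighted estimates.** For $b>0$ and an integer $K\ge0$, put
$$\omega(k)=e^{b\min(|k|,K)},\qquad\|g\|_a=\sup_k(1+|k|)^a\omega(k)|g_k|.$$
The weight $\omega$ is submultiplicative. So for $a\ge2$,
$$\|gh\|_a\le C_a(\|g\|_a\|h\|_2+\|g\|_2\|h\|_a).$$
Consequently
$$\|g\|'=\|g\|_9+q^{-1}\|g\|_{10}\qquad\text{and}\qquad\|g\|''=\|g\|_7+q^{-3}\|g\|_{10}$$
are algebra norms with absolute multiplication constants.

Suppose that $\|u\|_{10}\le B$. The constants below depend on $B$ and the billiard, but not on $b$, $K$ or $q$.

Let $\alpha,\tau$ be complex numbers with $|\alpha|,|\tau-t|\le q^{-5/4}$, and put $\mathcal E=\tilde E(\cdot+\alpha,\tau)$. The corresponding increment is $f(v)=\tilde u(\cdot+\alpha+\tau v)-\tilde u(\cdot+\alpha)$, and it satisfies $\|f(v)\|'\le C/q$. So the remainder in (3) is $O(q^{-2})$ in $\|\cdot\|'$. By (4), the linear term is a Fourier multiplier of size $O(\min(1,k^2/q^2))$ applied to $\tilde u$. Hence
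$$\|\mathcal E\|_8\le Cq^{-2},\qquad\|\mathcal E\|_{10}\le C,$$
and the $q$-th Fourier coefficient satisfies
$$\big[\tilde E(\cdot,t)\big]_q=-\frac{18}{\pi^2}u_q+O\big(q^{-11}/\omega(q)\big).\tag{8}$$

On the polydisc of half the radius, Cauchy's estimates and the inequality $\|\mathcal E_\alpha\|_7\le\|\mathcal E\|_8$ give
$$\|\mathcal E\|''+\|t\mathcal E_\tau\|''+\|\mathcal E_\alpha\|''\le Cq^{-7/4}.$$
We may therefore substitute $\alpha=w$ and $\tau=t(1+p)$ in the Taylor series of these three functions whenever $\|p\|''=O(q^{-7/4})$. The resulting maps of $p$ have Lipschitz constant $O(q^{-1/2})$.

Thus (6) for $\tilde E$ has a real solution with $\|p\|''\le Cq^{-7/4}$. For this solution,
$$\|\tilde V-\tilde E_\xi(\cdot,t)\|''\le Cq^{-9/4}.$$
On the other hand, (7) gives $|\tilde V_q|=|\tilde\Lambda_q|\le Cq^{-10}/\omega(q)$. Taking $q$-th Fourier coefficients and using (8), we obtain
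$$(1+q)^{10}\omega(q)|u_q|\le Cq^{-1/4}.\tag{9}$$

**Step 3: induction on $K$.** Put $B=1+2\sup_k(1+|k|)^{10}|u_k|$. Choose $q_0$ so that (9) holds, with right side at most $1/2$, for all $q\ge q_0$. Then choose $b$ with $e^{bq_0}\le2$.

The bound $\|u\|_{10}\le B$ holds for $K=0$. If it holds for $K$, then it holds for $K+1$: use (9) for $|k|\ge q_0$, and the choice of $b$ for $|k|<q_0$. Letting $K\to\infty$ gives $|u_k|\le Be^{-b|k|}$. ∎

## 4. Holomorphic action-angle coordinates

**Proposition 4.** *Near $\varepsilon=0$ there are real-analytic coordinates $(x,t)$, with $x\in\mathbb R/2\pi\mathbb Z$, in which*
$$T(x,t)=(x+t,t),\qquad\sigma(x,t)=(x,-t),\qquad P^*\Omega=t\,m(t)\,dt\wedge dx.$$
*Moreover $m(0)\neq0$, $x=\xi+O(\tau)$ and $t=\tau+O(\tau^2)$.*

*Proof.* We use charts in which the area form is as stated and
$$T=(x+t+a,\ t+b),\qquad a=b=0\ \text{ on } t=0.$$
A form $t\,\tilde m(x,t)\,dt\wedge dx$ is brought to the stated shape by *averaging*: let $m(t)$ be the mean of $\tilde m$, and replace $x$ by $\int_0^x\tilde m\,dx/m$.

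Area preservation gives $b_t(x,0)=0$. Also, let $M(t)=\int_0^t t\,m\,dt$. The closed form $T^*(M\,dx)-M\,dx$ vanishes on $t=0$, so
$$\int_0^{2\pi}M(t+b)(1+a_x)\,dx=2\pi M(t).\tag{10}$$

**Initial chart.** By (5) and averaging, we can arrange $a=O(t^j)$ and $b=O(t^{j+1})$ with $j=2$. To raise $j$, note that the leading coefficient $b_*(x)$ of $b$ has mean zero by (10). Replace $t$ by $t-t^j\int b_*$ and average. Then $b=O(t^{j+2})$, and area preservation gives $a_x=O(t^{j+1})$. Absorbing the mean of $a$ into $t$ completes the step. So $j$ can be made as large as we wish.

**Iteration.** Put
$$D_\rho=\{|\operatorname{Im}x|<\rho,\ |t|<\rho\},\qquad D'_\rho=D_\rho\cap\{|\operatorname{Im}(x+t)|<\rho\}.$$
Suppose that $|a|,|b|\le\mu$ on $D'_\rho$, and that $m$ is close to a fixed nonzero constant. Let $0<\Delta<\rho/2$, with $\mu$ smaller than a large fixed power of $\Delta$. Write $O_*$ for bounds up to a factor $C(\Delta^{-1}\log(1/\mu))^{C}$, where the exponent is absolute. We construct a change of coordinates of size $O_*(\mu)$ after which the error on $D'_{\rho-\Delta}$ is $O_*(\mu^2)$.

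Let $b_k(t)$ be the Fourier coefficients of $b$, and put $\rho_1=\rho-\Delta/8$. We claim that for $k\neq0$ and every $t_l=2\pi l/|k|$ with $|t_l|<\rho_1$,
$$b_k(t_l)=O_*(\mu^2)\,e^{-|k|\rho_1}.\tag{11}$$
This is trivial if $l=0$ or $|k|>8\Delta^{-1}\log(1/\mu)$.

In the remaining cases take $k>0$. For $|\operatorname{Im}x|<\rho_1$, Rouché's theorem gives a unique $t=g(x)$ with $|t-t_l|\le\sqrt\mu$ for which $T^k$ advances $x$ by $2\pi l$. This function is holomorphic, and $g=t_l+O(k\mu)$.

Now let $x$ be real. At $t=t_l\pm\sqrt\mu$, the map $T^k$ advances $x$ by $2\pi l\pm k\sqrt\mu+O(k^2\mu)$ and changes $t$ by $O(k\mu)$. So for some intermediate $t$, the foot point on $\gamma$ makes exactly $l$ turns. By (P) this orbit is periodic, and therefore $t=g(x)$.

Thus $\sum_{j<k}b(T^j(x,g(x)))$ vanishes for real $x$, and hence on the whole strip. It follows that $\sum_{j<k}b(x+jt_l,t_l)=O_*(\mu^2)$ on the strip. This proves (11).

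Next we divide by $e^{ikt}-1$. The shape of $D'_\rho$ gives
$$|b_k(t)|\le\mu e^{-|k|\rho}\max(1,|e^{ikt}|).$$
For each $k\ne0$, choose a circle $|t|=\rho^{(k)}\in(\rho-\Delta/4,\rho_1)$ on which $|e^{ikt}-1|\ge c\Delta\max(1,|e^{ikt}|)$. Let $v_k$ be the Cauchy integral of $b_k/(e^{ikt}-1)$ over this circle. For $|t|<\rho-\Delta/2$ we have $v_k=O_*(\mu)e^{-|k|\rho}$, and the residue theorem gives
$$b_k-(e^{ikt}-1)v_k=\sum_{|t_l|<\rho^{(k)}}b_k(t_l)\frac{e^{ikt}-1}{ik(t-t_l)}.$$
There are $O(|k|)$ terms, and each fraction is bounded by $\max(1,|e^{ikt}|)$. Also $b_0=O_*(\mu^2)$, by (10) and the maximum principle.

Hence $v=\sum v_ke^{ikx}$ is $O_*(\mu)$ on $D_{\rho-\Delta/2}$, and
$$v(x+t,t)-v(x,t)=b+O_*(\mu^2)\quad\text{on }D'_{\rho-\Delta/2}.$$
Differentiating at $t=0$ shows that $v(x,0)=O_*(\mu^2)$. Subtracting this function, we may assume that $v(x,0)=0$.

Replace $t$ by $t-v$ and average. Now $b=O_*(\mu^2)$ and $a=O_*(\mu)$. Area preservation gives $a_x=O_*(\mu^2)$. Absorbing the mean of $a$ into $t$ completes the step.

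Start with $\rho=\delta$ and $\mu=O(\delta^j)$, taking first $j$ large and then $\delta$ small. Use $\Delta=2^{-i-2}\delta$ at step $i\ge0$. The errors then satisfy $\mu_{i+1}\le\mu_i^{3/2}$. The charts converge on $D_{\delta/2}$ to a real chart with $T=(x+t,t)$.

**Normalization.** An invariant analytic function depends only on $t$, so $t\circ\sigma=\phi(t)$ for some $\phi$. The function $g=x\circ\sigma-x$ satisfies $g\circ T-g=-\phi(t)-t$. Taking the mean over $x$ gives $\phi(t)=-t$. So $g=g(t)$, and $g$ is odd because $\sigma^2=\mathrm{id}$. Replace $x$ by $x+g(t)/2$.

Finally, $t=(dx/d\xi)\tau+O(\tau^2)$. Comparing area forms with (5) shows that $(dx/d\xi)^3$ is constant on $\tau=0$. So $x=\xi$ there, after a translation. ∎

**Lemma 5.** *Suppose that $(\gamma,n)$, as a function of $\xi$, continues holomorphically along a segment $L$ that starts on the real axis. Suppose that $ds/d\xi\neq0$ and $\kappa\ne\beta$ on $L$. Then the coordinates $(x,t)$ continue holomorphically to a neighbourhood of $L\times\{\tau=0\}$.*

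*Proof.* The map $T$ continues along $L$ and keeps the form (5). Fix $R>0$ so that it is holomorphic for $\operatorname{dist}(\xi,L)\le2R$ and small $\tau$. Suppose that $(x,t)$ has been continued to a point of $L$, which we take as the origin of $\xi$.

Let $w$ be real, $j=\lfloor w\rfloor$, and $|\tau|\le\min(\delta,R/|w|)$. By (5), the point $T^{-j}(w\tau,\tau)$ is within $O(|\tau|)$ of the origin, uniformly in $w$. We have
$$t=t\circ T^{-j},\qquad x=(x+jt)\circ T^{-j}.$$
So for small $\delta$, and $F=x$ or $F=t$, the germ $\tau\mapsto F(w\tau,\tau)$ extends to this disc with a bound $M_0$ independent of $w$.

By Cauchy's inequality, each homogeneous Taylor component $F_k$ of $F$ is bounded by $M_0$ on the real rectangle $[-R,R]\times[-\delta,\delta]$. Bernstein's inequality says that a polynomial of degree $k$ bounded by $1$ on $[-1,1]$ is bounded by $(1+\sqrt2)^k$ on the unit disc. Applying it in each variable gives $|F_k|\le6^kM_0$ for complex $|\xi|\le R$ and $|\tau|\le\delta$.

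So $F$ is holomorphic for $|\xi|<R/6$ and $|\tau|<\delta/6$. Since $R$ is fixed, finitely many such steps cover $L$. The relations $x=\xi+O(\tau)$ and $t=\tau+O(\tau^2)$ persist, so $(x,t)$ remain coordinates. ∎

## 5. Chains of reflections

From now on, assume that **$\gamma$ is not a circle**. Scalar products are extended complex bilinearly.

Let $Q(x,t)$ be the foot point and $P(x,t)$ the Larmor centre. For any number $j$ put
$$P_j=P(x+jt,t),\qquad Q_j=Q(x+jt,t).$$
Since $\iota(x,t)=(x+t,-t)$, we have $P_j\circ\iota=P_{-j}$. The functions $y=x+t/2$ and $I=t^2$ descend through the fold $P_0$ to holomorphic coordinates near the curve $C$.

For integers $j$, the following algebraic differential relations hold:

- $dQ_j$ has rank one, and its image is not isotropic;
- $|P_{j-1}-Q_j|^2=r^2$;
- $P_j$ is the mirror image of $P_{j-1}$ in the line through $Q_j$ normal to $dQ_j$.

Let $\partial_1,\partial_2$ denote differentiation with respect to the Cartesian coordinates of $P_0$. Write $\langle\cdots\rangle$ for the field generated over $\mathbb Q(r)$ by the coordinates of the list and all their derivatives. The field
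$$\mathcal L=\langle P_j,Q_j:j\in\mathbb Z\rangle$$
is countable and invariant under $T$ and $\iota$. Its elements are real meromorphic germs along a fixed real annulus $|t|<\delta$.

For $N\ge1$ put
$$\mathcal F_N=\langle P_0,P_N\rangle\ \subset\ \mathcal L_N=\langle P_0,Q_1,P_1,\dots,Q_N,P_N\rangle.$$
Fix a small disc $\mathbb D$ in the $x$-plane with real centre $x_*$. Choose $p=(x_0,t_0)$ sufficiently close to $(x_*,0)$, depending on $N$, with $t_0\neq0$. By countability, we may assume that every nonzero element of $\mathcal L_N$ is holomorphic and nonzero at $p$. Let $\zeta=P_0-P_0(p)$.

**Lemma 6.** *Let $g\mapsto\hat g$ be a differential ring homomorphism $\mathcal L_N\to\mathbb C[[\lambda,\zeta]]$ that reduces modulo $\lambda$ to Taylor expansion at $p$. Suppose that it fixes $r$, that $\hat P_0=P_0$, and that $\hat P_N=P_{\nu(\lambda)}$ with $\nu\in N+\lambda\mathbb C[[\lambda]]$. Then the homomorphism does not depend on $\lambda$, and $\nu=N$.*

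*Proof.* Parametrize $\gamma$ by $\xi$, and write $Q_j=\gamma(S_j)$. Because $\hat Q_j$ has rank one in $\zeta$, it lies on a formal mirror:
$$\hat Q_j=(\gamma+\varphi_jn)(\hat S_j),\qquad\varphi_j=\sum_{k\ge1}\lambda^k\varphi_{jk}(\xi).$$
Each $\varphi_{jk}$ is a formal series at $S_j(p)$. The circles meet $\gamma$ transversally at $p$, so the mirrors and $P_0$ determine the whole chain. It suffices to show that every $\varphi_j$ is zero.

**The series $\varphi_{jk}$ converge on a common disc.** Let $V_j$ be the normal velocity of the $j$-th mirror with respect to $\lambda$, and let $\hat\varepsilon_j$ be the angle of reflection there. Apply (1) in the variables $(x,t,\lambda)$ before and after each reflection, and add. This gives
$$-2r\,d_{x,t}\Big(\sum_jV_j\sin\hat\varepsilon_j\Big)=\nu'(\lambda)\,t^2m(t)\,dt.$$
The coefficient of $\lambda^{k-1}$ has the form
$$d\Big(\sum_j\varphi_{jk}(S_j)\sin\varepsilon_j\Big)=\alpha_k.\tag{12}$$
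Here $\alpha_k$ is a polynomial in the quantities $\varphi_{il}^{(e)}(S_i)$ with $l<k$, and its coefficients are holomorphic near $\mathbb D\times\{t_0\}$.

We show by induction on $k$ that $\varphi_{jk}$ is holomorphic on $S_j(\mathbb D,t_0)$. Differentiate (12) a further $N-1$ times, in all directions. The terms of top order are
$$\sum_j\varphi_{jk}^{(N)}(S_j)\sin\varepsilon_j\,(dS_j)^N.$$
Since $dS_j=dx+j\,dt+O(t)$, the symmetric powers $(dS_j)^N$ are linearly independent. Also $\sin\varepsilon_j\ne0$ for small $t\neq0$. So we can solve for the $N$-th derivatives.

Restricting to $t=t_0$ gives a linear system of ordinary differential equations for the quantities $\varphi_{jk}^{(e)}(S_j(x,t_0))$, $e<N$. Its coefficients and right side are holomorphic on $\mathbb D$. Its formal solution therefore converges and extends to $\mathbb D$. This completes the induction.

Since $t_0$ is small, all the $\varphi_{jk}$ are holomorphic on a fixed smaller disc about $x_*$. The identity $\hat P_N=P_{\nu(\lambda)}$ now extends, coefficient by coefficient in $\lambda$, to $x$ near $x_*$ and $0<|t|<2|t_0|$.

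**The most singular terms at $t=0$.** Suppose that $a$ is the least index for which some $\varphi_{ja}\neq0$. Truncate the mirrors after order $\lambda^{aN}$, so that they become holomorphic families.

In the coordinates $(y,I)$, the fold curve of the $j$-th mirror is $I+\Psi_j(y,\lambda)=0$, where
$$\Psi_j=\lambda^a\psi_j(y)+O(\lambda^{a+1}),\qquad\psi_j=-dI(n)\,\varphi_{ja},\qquad dI(n)\ne0.$$
Put $\tau_j=\sqrt{I+\Psi_j}$. Reflection in this mirror is a holomorphic function of $(y,\tau_j,\lambda)$. It is the identity when $\tau_j=0$, and it equals $(y+\tau_j,I)$ modulo $\lambda^a$. So it has the form
$$(y,I)\mapsto(y+\tau_j,\ I)+O(\lambda^a\tau_j).$$

Start from $I=t^2$, put $\mu=\lambda^a/t^2$, and compose the $N$ reflections. The total increment of $y$ is $tH(y,t,\mu,\lambda)$, where $H$ is holomorphic for small $(t,\mu,\lambda)$ and
$$H(y,0,\mu,0)=\sum_{j=1}^N\sqrt{1+\mu\psi_j(y)}.$$
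We know that $H(y,t,\lambda^a/t^2,\lambda)\equiv\nu(\lambda)$ modulo $\lambda^{aN+1}$. In $H$, only the monomial $\mu^k$ contributes to $\lambda^{ak}t^{-2k}$. Hence $\sum_j\psi_j^k=0$ for $k=1,\dots,N$. By Newton's identities every $\psi_j$ vanishes, which is a contradiction. ∎

**Lemma 7.** *The field $\mathcal L_N$ is a finite algebraic extension of $\mathcal F_N$.*

*Proof.* If it is not algebraic, then $\mathcal L_N$ has a nonzero derivation $\mathfrak d$ that vanishes on $\mathcal F_N$. The formula
$$\hat g=\sum_{k,\alpha}(\mathfrak d^k\partial^\alpha g)(p)\,\frac{\lambda^k\zeta^\alpha}{k!\,\alpha!}$$
then contradicts Lemma 6 with $\nu=N$. The extension is finite because the derivatives of an algebraic element $g$ lie in $\mathcal F_N(g)$. ∎

For $l\ge2$ put
$$\mathcal K_l=\langle P_0,\ P_j:|j|\ge l\rangle.$$
This field is invariant under $\iota$. By Lemma 7, $Q_1$ and $P_{\pm1}$ are algebraic over it. Algebraic conjugation over $\mathcal K_l$ commutes with the derivations.

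**Lemma 8.** *The vectors $P_1$ and $P_{-1}$ are not conjugate over $\mathcal K_l$.*

*Proof.* Suppose that they are. For $j\ge l$, differentiation with respect to $P_{-j}$ is a $\mathcal K_l$-linear combination of $\partial_1,\partial_2$. Composing with $T^j$, we see that $(P_0,P_{j-1})$ and $(P_0,P_{j+1})$ satisfy the same algebraic differential equations over $\mathbb Q(r)$.

Put $N=l$. A differential polynomial that vanishes on $(P_0,P_N)$ then vanishes on $(P_0,P_\nu)$ for $\nu=N,N+2,N+4,\dots$. Its value on $(P_0,P_\nu)$ is a Laurent series in $t$ whose coefficients are polynomials in $\nu$. So it vanishes for all $\nu$.

Therefore $P_0\mapsto P_0$, $P_N\mapsto P_{N+\lambda}$ defines a differential homomorphism $\mathcal F_N\to\mathbb C[[\lambda,\zeta]]$. Denominators map to units by the choice of $p$. By Lemma 7 and Hensel's lemma, applied to a primitive element, it extends to $\mathcal L_N$ and lifts Taylor expansion. The extension is differential, as one sees by differentiating the minimal polynomial. This contradicts Lemma 6. ∎

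The circles of radius $|r|$ centred on $C$ have two envelopes, namely $\gamma$ and
$$\gamma^*=\gamma+2rn.$$

**Proposition 9.** *At a generic real point of $t=0$, every conjugate $\tilde Q\neq Q_1$ of $Q_1$ over $\mathcal K_l$ is a nonconstant map into $\gamma^*$. If $2r\kappa<1$ somewhere on $\gamma$, then $Q_1\in\mathcal K_l$.*

*Proof.* At a generic real point $(y_0,0)$, Puiseux's theorem represents the conjugates as meromorphic germs in $(y,t^{1/e})$ for some $e$. The involution $\iota:(y,t)\mapsto(y,-t)$ lifts to an automorphism of this field of germs.

Let $(\tilde Q,\tilde P)$ be a conjugate of $(Q_1,P_1)$. It satisfies the same three relations with $P_0$. Also, $\tilde P\circ\iota$ is a conjugate of $P_{-1}$. By Lemma 8,
$$\tilde P\circ\iota\ \text{ is not a conjugate of }P_1.\tag{13}$$

Use the isotropic coordinates $z,w=X_1\pm iX_2$, and compactify the complex plane to $\mathbb P^1\times\mathbb P^1$. The circle with centre $(Z,W)$ is $(z-Z)(w-W)=r^2$. Its points at infinity are $(Z,\infty)$ and $(\infty,W)$.

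For generic $y_0$, the germ $\tilde Q$ is a holomorphic map into $\mathbb P^1\times\mathbb P^1$. Its restriction $\Gamma(y)$ to $t=0$ lies on the circle centred at $C(y)$.

The curve $\Gamma$ is not constant. Indeed, the points at infinity of these circles move with $y$. A finite common point would equal $C\pm rn$, which would make $\gamma$ a circle.

So we may assume that $\Gamma$ is an immersion. Since $\tilde Q$ has rank one, its image lies in $\Gamma$. In particular, $\Gamma$ is generically finite and not isotropic.

Suppose that the circle centred at $C(y_0)$ crosses $\Gamma$ transversally. By the implicit function theorem, $\tilde Q$ and $\tilde P$ are then holomorphic functions of $P_0$. So $\tilde P\circ\iota=\tilde P$, contrary to (13).

Hence $\Gamma$ is an envelope, and it equals $\gamma$ or $\gamma^*$. If it equals $\gamma$, then $\tilde Q$ is $Q_1$ or $Q_0$. The case $\tilde Q=Q_0$ gives $\tilde P=P_{-1}$, contrary to Lemma 8. This proves the first statement.

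For the second statement, choose $y_0$ where $2r\kappa<1$, and suppose that $\Gamma=\gamma^*$. The circle centred at $P_0$ meets $\gamma^*$ in two nearby points, which $\iota$ exchanges. Apply (2) to $\gamma^*$, whose curvature is $\kappa/(1-2r\kappa)$, with $-r$ in place of $r$. The angles of intersection with $\gamma$ and $\gamma^*$ then satisfy
$$\varepsilon^2=(2r\kappa-1)\,\varepsilon_*^2+O(\varepsilon_*^3).$$
So for small real $t\ne0$, the two points on $\gamma^*$ are nonreal and complex conjugate. The field $\mathcal K_l(Q_1)$ is real, so both points are algebraic conjugates of $Q_1$. This contradicts (13). ∎

## 6. The Lazutkin strip has a natural boundary

Call a local coordinate on $\gamma$ **maximal** if the germ $(\gamma,n)$, as a function of that coordinate, extends meromorphically to a domain $D$ such that

- $D$ is $\mathbb C$ or an open strip between two parallel lines, and
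- there is no meromorphic continuation through any point of $\partial D$.

**Proposition 10.** *If $2r\kappa<1$ somewhere on $\gamma$, then $\xi$ is maximal. In all cases, either $\xi$ is maximal or $\gamma^*$ is an analytic continuation of $\gamma$ as a complex curve.*

*Proof.* Assume that $2r\kappa<1$ somewhere, or that $\gamma^*$ is not a continuation of $\gamma$. Let $|\operatorname{Im}\xi|<H$ be the largest strip on which $(\gamma,n)$ is meromorphic. Suppose that $H<\infty$ and that $(\gamma,n)$ continues through a boundary point. By real symmetry, we may take this point on the upper edge.

The points at which the hypotheses of Lemma 5 fail form a discrete set. So the lemma applies to some vertical segment that crosses the upper edge. After decreasing $\delta$, the maps $P$ and $Q$ are holomorphic on a box
$$|\operatorname{Re}x-x_1|<\eta,\qquad-\eta<\operatorname{Im}x<H+\eta,\qquad|t|<\delta.\tag{14}$$

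Let $h(t)$ be the supremum of those $h$ for which $P$ and $Q$ continue meromorphically, in both variables, to a neighbourhood of $\{0\le\operatorname{Im}x\le h\}\times\{t\}$. This function is positive and lower semicontinuous.

It is also superharmonic or identically infinite. Indeed, Levi's continuity principle [S] continues a meromorphic function along any continuous family of analytic discs whose first member and whose boundaries lie in its domain. Let $g$ be a polynomial with $0<\operatorname{Re}g<h$ on the boundary of a disc. Apply the principle to the discs $t\mapsto(c+i\lambda g(t),t)$, for $c\in\mathbb R$ and $0\le\lambda\le1$. It gives $h\ge\operatorname{Re}g$ inside.

Call a real $t_0$ *generic* if $t_0/2\pi$ is irrational and no nonzero element of $\mathcal L$ has a zero or pole along the whole line $t=t_0$. All but countably many $t_0$ are generic.

**Claim.** For generic $t_0\in(-\delta,\delta)$ we have $h(t_0)\ge H+\eta$.

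Suppose not, and let $\Sigma$ be the circle $\operatorname{Im}x=h(t_0)$ in $\mathbb C/2\pi\mathbb Z$. Call $x\in\Sigma$ *good* if $P$ continues meromorphically from below to a neighbourhood of $(x,t_0)$. By (14), there is an arc of good points. Identities in $\mathcal L$ persist under continuation along the real annulus and then upward towards $\Sigma\times\{t_0\}$.

*Only finitely many points are bad.* Given $x\in\Sigma$, choose integers $j<0<k$ for which $x+jt_0$ and $x+kt_0$ are good. By Lemma 7, shifted by $T^j$, the coordinates of $P$ satisfy separable monic equations whose coefficients are meromorphic near $(x,t_0)$. By genericity, at all points of $\Sigma\setminus\{x\}$ near $x$ these coefficients are holomorphic and the discriminants are nonzero. Such points are good. By compactness, the bad set is finite.

*Goodness propagates.* Let $x$ be good. The points $x+jt_0$ are distinct, so they are good for all $|j|\ge l$, for some $l$. Every element of $\mathcal K_l$ is then meromorphic near $(x,t_0)$.

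If $2r\kappa<1$ somewhere, then $Q_1\in\mathcal K_l$ by Proposition 9, so $Q_1$ is meromorphic there.

In the other case, suppose that $Q_1$ has nontrivial local monodromy near $(x,t_0)$. Continue it from near $t=0$ to that neighbourhood, around a loop, and back. The result is a different conjugate of $Q_1$, which maps into $\gamma^*$ by Proposition 9. Along a generic such path, $Q_1$ is holomorphic of rank exactly one. Its images continue the curve $\gamma$ to $\gamma^*$, contrary to our assumption. So $Q_1$ is single-valued near $(x,t_0)$. Being algebraic over the meromorphic functions, it is meromorphic.

In both cases the reflection law shows that $P_1$ is meromorphic too. Hence $x+t_0$ is good, and $Q$ continues there. Every point of $\Sigma$ is a forward iterate of a point in the good arc. So $P$ and $Q$ continue across all of $\Sigma$, contradicting the definition of $h(t_0)$. The claim follows.

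A real interval with a countable set removed is not thin at $0$ [R, §3.8]. For the superharmonic function $h$, this means that $h(0)$ is the lower limit of $h$ along that set. So $h(0)\ge H+\eta$.

But $Q(x,0)=\gamma$ and $P(x,0)=\gamma+rn$. By real symmetry, $(\gamma,n)$ is then meromorphic for $|\operatorname{Im}\xi|<H+\eta$. This contradicts the choice of $H$. ∎

## 7. Comparing the two ends

Now fix $r>0$. The parallel curve $\gamma+crn$ has signed length element
$$ds_c=ds-cr\,d\theta=r(\rho-c)\,d\theta,\qquad\rho=\frac1{r\kappa}.$$
For $a\neq b$, define a local coordinate $x_{a,b}$ at a generic point of $\gamma$ by
$$(dx_{a,b})^3=ds_a\,(ds_b)^2.$$
Up to affine changes, the Lazutkin coordinates of the two ends are $x_{0,1}$ and $x_{0,-1}$.

The curvature is positive somewhere, so $2(-r)\kappa<1$ there. Proposition 10, applied with $-r$, shows that **$x_{0,-1}$ is maximal**.

Apply Proposition 10 with $r$. Either $x_{0,1}$ is maximal, or $(\gamma,n)$ continues analytically to $(\gamma+2rn,\pm n)$. In the latter case, continue $x_{0,-1}$ along a generic such path. It becomes $x_{2,1}$ or $x_{2,3}$, up to an affine change. That coordinate is then maximal, because $(\gamma,n)$ and $(\gamma+2rn,\pm n)$ determine each other linearly. So **one of $x_{0,1}$, $x_{2,1}$, $x_{2,3}$ is also maximal**.

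Denote these two maximal coordinates by $x=x_{a,b}$ and $x'=x_{a',b'}$, with domains $D$ and $D'$. In every case
$$b'\notin\{a,b\},\qquad b\notin\{a',b'\}.$$
The next three steps are symmetric in the two coordinates.

**Two kinds of points.** On $D$, the functions $m_c=ds_c/dx$ are meromorphic and satisfy
$$m_am_b^2=1,\qquad m_a-m_b=(b-a)\,r\,\frac{d\theta}{dx}.$$
The function $e^{i\theta}$ is meromorphic, so $d\theta/dx$ has at most simple poles. Hence $m_b$ has no zeros, since a zero would give $m_a$ a pole of order at least two. Every point of $D$ is therefore of one of two kinds:

- *Ordinary:* $n$ is finite, and $m_a,m_b$ are finite and nonzero.
- *Special:* $n$ has a pole, $m_a$ has a double zero, and every other $m_c$ has a simple pole. Here $\rho=a$.

We continue $x'$ along paths in $D$ that avoid the special points and the zeros of
$$(dx'/dx)^3=m_{a'}m_{b'}^2.\tag{15}$$
Along such a path $x'$ is a local coordinate, so $(\gamma,n)$ continues as a function of $x'$. By maximality, all values of $x'$ lie in $D'$.

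**At an ordinary point $x_1$.** The right side of (15) is holomorphic. So $x'-x_1'\sim c(x-x_1)^e$ for some finite $x_1'$, some $c\ne0$ and some $e\ge1$. Going around $x_1$ sweeps out a punctured neighbourhood of $x_1'$, so $x_1'\in D'$.

Since $n$ is finite, $x_1'$ is an ordinary point of $D'$. Thus $ds_{b'}/ds_{a'}$ is finite and nonzero there. The numbers $m_{a'}(x_1)$ and $m_{b'}(x_1)$ cannot both vanish, because $m_c$ is affine in $c$ and $m_a\ne0$. So neither vanishes.

It follows that $\rho$ omits the values $b$ and $b'$ on $D$. If $a'\neq a$, it also omits $a'$.

**At a special point $x_1$.** If $a'=a$, the right side of (15) is finite and nonzero.

If $a'\neq a$, it has a triple pole, so $x'$ has a logarithmic singularity. Its values then lie in no strip, and so $D'=\mathbb C$. But by the previous step, with the roles exchanged, $\rho$ omits the three values $a,b,b'$ on $D'$. By Picard's theorem $\rho$ is constant, contrary to our assumption. So this case does not occur.

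**Conclusion.** The right side of (15) is holomorphic and has no zeros on the simply connected domain $D$. So $x'=\Phi(x)$ for an open holomorphic map $\Phi:D\to D'$. By symmetry, $\Phi$ is biholomorphic. Moreover,
$$\Phi'(x)^3=\frac{(\rho-a')(\rho-b')^2}{(\rho-a)(\rho-b)^2}.\tag{16}$$

Take $x=x_{0,-1}$. Since $\gamma$ is closed, the right side of (16) is periodic in $x$, and hence so is $\Phi'$. Thus $\Phi$ conjugates a nontrivial translation to a translation.

If the domains are planes, then $\Phi$ is affine. If they are strips, then $\Phi$ maps the two ends of one to the two ends of the other, so it is again affine. Hence the right side of (16) is constant. It is a nonconstant rational function of $\rho$, so $\rho$ is constant.

This contradicts the assumption that $\gamma$ is not a circle. Theorem 1 and Corollary 2 are proved. ∎
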